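\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The K\"ovner--Besicovitch measure of symmetry in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every convex body in $\RR^3$ contains a centrally symmetric convex body with at least half of its volume. This is sharp for the tetrahedron. The sharp upper bound for the volume of the Blaschke body follows.
\end{abstract}

\maketitle

\section{Introduction and results}
This note determines how small the largest centrally symmetric part of a three-dimensional convex body can be. The \emph{K\"ovner--Besicovitch measure of symmetry} of a convex body $K\subset\RR^n$ is
\[
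 \sigma(K)=\max_{z\in\RR^n}\frac{|K\cap(z-K)|}{|K|},
\]
where $|\cdot|$ denotes volume, or area for planar sets.

\subsection{The measure of symmetry}
In the plane $\sigma\ge 2/3$, with equality for triangles, by a theorem of K\"ovner and of Besicovitch \cite{Be}. F\'ary and R\'edei \cite{FR} computed $\sigma$ for simplices, and simplices are conjectured to minimize $\sigma$ in every dimension; see \cite{Gr,Sa,HSTV}. The conjecture has been open for all $n\ge3$. Stein's bound $2^{-n}$ \cite{St} was improved for large $n$ in \cite{HSTV,CHMT}. For $n=3$ the conjectured value is $1/2$. The best published bound that I know is $2/9$, which comes from the inscribed parallelepipeds of Bielecki and Radziszewski \cite{BR}.

\begin{theorem}\label{thm.main}
Every convex body $K\subset\RR^3$ satisfies $\sigma(K)\ge 1/2$.
\end{theorem}

A tetrahedron attains the bound. Its largest symmetric part is the octahedron spanned by the midpoints of its edges \cite{FR}.

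\subsection{A planar inequality}
I minimize $\sigma$ among polytopes with a bounded number of facets. Minimizing over polytopes of bounded complexity is a standard device; see \cite{CLXX} for a recent use. Move the optimal center of a minimizer $K$ to the origin. By a first variation, $-K$ covers the same fraction $\sigma(K)/2$ of each facet $F$ whose plane it crosses, and the covered part has the same centroid as $F$. Since $-K$ also contains $-F$, convexity limits how far $-K$ can extend beyond $F$. The next theorem makes this quantitative.

\begin{theorem}\label{thm.planar}
Let $F,H\subset\RR^2$ be convex polygons. Suppose that $G=F\cap H$ satisfies $0<|G|<|F|/4$ and that $F$ and $G$ both have centroid $0$. For $0\le s\le1$ let
\[
 Z_s=\{z\in(1+s)F : z-sF\subseteq H\}.
\]
Then
\[
 \text{\textup{(a)}}\quad |Z_s|\le(1-s)^2|G|,\qquad\qquad
 \text{\textup{(b)}}\quad |Z_{1/4}|\le\tfrac14|G|.
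\]
\end{theorem}

If $H\subseteq F$, this follows from the Brunn--Minkowski inequality. The difficulty is that $H$ may cross the boundary of $F$.

\subsection{Blaschke bodies}
B\"or\"oczky, B\'ar\'any, Makai and Pach \cite{BBMP} showed that if simplices minimize $\sigma$, then they maximize the volume of the Blaschke body among bodies of given volume. Saroglou \cite{Sa} proved that the two problems have the same extremal bodies. The resulting sharp inequality in $\RR^3$ is stated in the last section.

\section{Planar setup}
Let $F,H,G$ be as in Theorem \ref{thm.planar}. Scale so that
\[
 |G|=\tfrac14,\qquad |F|>1,
\]
and put $L=-F$.

\subsection{Mixed areas and profiles}
Support functions $h_C$ are evaluated on linear functionals. For an edge $e$ of a polygon $P$, let $u_e$ be the outer normal functional whose norm is the length of $e$. The mixed area is then given by $2V(P,C)=\sum_e h_C(u_e)$.

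Once a functional $u\neq0$ is fixed, lengths along the lines $u=x$ are divided by $\|u\|$. The \emph{profile} of $C$ assigns to $x$ the length of $C\cap\{u=x\}$. It is concave on its support and has integral $|C|$. If $u(a)=u(b)=1$, then $[a,b]$ has length $|\det(a,b)|$. The \emph{$u$-width} of $C$ is the length of the interval $u(C)$.

I use the following classical facts \cite{BF,Sch}. Minkowski's inequality says that $V(C,C')^2\ge|C||C'|$. Frobenius' inequality says that
\begin{equation}\label{eq.frob}
 2V(C,C')\ge\frac{d}{d'}|C'|+\frac{d'}{d}|C|
\end{equation}
if $C,C'$ have $u$-widths $d,d'$. As $F$ has centroid $0$, we have $L\subseteq 2F$ and $F\subseteq 2L$, and a half-plane containing $0$ contains at least $4/9$ of the area of $F$.

\begin{lemma}\label{lem.moment}
Let $g\ge0$ be continuous and concave on $[0,D]$, and put $A=\int g$ and $M=\int tg(t)\,dt$. Then
\[
 g(0)D^2\le 4AD-6M,\qquad g(0)M\le\tfrac23A^2,\qquad \tfrac13AD\le M\le\tfrac23AD.
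\]
\end{lemma}
\begin{proof}
The first inequality is linear in $g$ and is an equality for $g=1-t/D$, so we may assume $g(0)=0$. Then $g(t)/t$ is nonincreasing. The function $(4D-6t)t$ has integral zero and is first positive, then negative. Hence $\int(4D-6t)g\ge0$. The second inequality follows by maximizing over $D$. The third follows by applying the first to $g(t)$ and to $g(D-t)$.
\end{proof}

Suppose that a line $u=1$ meets $G$ in a segment of length $\omega>0$. Call $t=1-u$ the \emph{depth}. Let $g(t)$, $0\le t\le D$, be the profile of $G\cap\{u\le1\}$ as a function of depth, and put $\rho=|G\cap\{u>1\}|$. Since $G$ has centroid $0$,
\begin{equation}\label{eq.center}
 \int_0^D g=\tfrac14-\rho,\qquad \int_0^D tg\ge\tfrac14 .
\end{equation}
Lemma \ref{lem.moment} gives
\begin{equation}\label{eq.omega}
 \omega D^2\le D-\tfrac32-4\rho D,\qquad \omega\le\tfrac16 .
\end{equation}
In particular $|\det(a,b)|\le1/6$ for all $a,b\in G$.

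The next lemma uses the familiar comparison with a triangle.

\begin{lemma}\label{lem.cap}
Let $f$ be the profile of $F$ divided by $|F|$, and let $k^2=\int_1^\infty f$ with $k\ge0$. Then $f(1)\ge2k(\frac23-k)$.
\end{lemma}
\begin{proof}
Assume $k>0$ and put $e=2k^2/f(1)$. Let $f^*(x)=f(1)(1+e-x)/e$ on $[1+e-e/k,\,1+e]$, and $f^*=0$ elsewhere. The functions $f$ and $f^*$ agree at $1$ and have equal integrals on each side of $1$. By concavity, on each side $f-f^*$ is first nonnegative and then nonpositive. So the mean $1+e-2e/(3k)$ of $f^*$ is at least the mean $0$ of $f$.
\end{proof}

\subsection{Windows}
A \emph{contact point} is a point of $G\cap\partial F$. An edge of $G$ is \emph{free} if it is not contained in $\partial F$. The line of a free edge supports $H$.

Measure an arc of $\partial F$ by the fraction of the area of $F$ in its sector from $0$. This makes $\partial F$ a circle of length $1$. Let $a\ne b$ be contact points on a line $u=1$, and take $k$ as in Lemma \ref{lem.cap}. If $k>0$, then $[a,b]$ is a full chord of $F$, so $f(1)<1/6$. Thus $k<1/6$ or $k>1/2$. Call $a,b$ \emph{near} in the first case and \emph{far} in the second. Also call them far if their line passes through $0$.

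The arc cut off by $[a,b]$ has measure $k^2+|\det(a,b)|/(2|F|)$. For near points this is less than $1/9$. For far points it is at least $2k/3>1/3$ by Lemma \ref{lem.cap}, and the other arc has measure at least $4/9$. If the line passes through $0$, both arcs have measure at least $4/9$. So being equal or near is an equivalence relation, and it has at most two classes. Moreover,
\begin{equation}\label{eq.far}
 \text{the line through far points leaves area $>\tfrac14$ of $F$ on each side.}
\end{equation}

Each class lies in an arc of measure less than $1/9$ whose endpoints $a,b$ belong to the class. If $a\neq b$, I call $I=[a,b]$ a \emph{window}. There are at most two windows. To a window we attach the functional $u$ with $u=1$ on $I$, the data $\omega,g,D,\rho,f$ defined above, and
\[
 \kappa=\int_1^\infty f,\qquad \eta=h_L(u).
\]
The points $a,b$ are vertices of $G$, and $G\cap\{u=1\}=I$. The cap $F\cap\{u>1\}$ lies in the cone over $I$. Each non-free edge of $G$ lies in the cone over a window.

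Lemma \ref{lem.cap} and $k<1/6$ give $\sqrt\kappa\le\omega/|F|$. In particular $\kappa<1/36$ and $\rho\le\kappa|F|\le1/36$. If $\omega<1/8$, the same lemma gives $k<7/60$, so $\omega\ge\frac{11}{10}k$ and
\begin{equation}\label{eq.kappa}
 \kappa\le\tfrac56\omega^2 .
\end{equation}

\begin{lemma}\label{lem.two}
If there are two windows $I_1,I_2$, then $u_1\le-1/2$ on $I_2$, or $u_2\le-1/2$ on $I_1$.
\end{lemma}
\begin{proof}
Choose an endpoint $p_1$ of $I_1$ maximizing $u_2$ and an endpoint $p_2$ of $I_2$ maximizing $u_1$. Suppose that the positive numbers $d_1=1-u_2(p_1)$ and $d_2=1-u_1(p_2)$ are both less than $3/2$. Then $u_1,u_2$ are independent. In these coordinates $p_1=(1,1-d_1)$ and $p_2=(1-d_2,1)$.

The open cone spanned by $p_1,p_2$ misses the cones over both windows. Hence the part of $F$ beyond $[p_1,p_2]$ lies in the triangle with vertices $p_1,p_2,(1,1)$. Its area is
\[
 \frac{|\det(p_1,p_2)|}{2}\Bigl(\frac1{d_1}+\frac1{d_2}-1\Bigr)^{-1}<\frac14,
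\]
contrary to \eqref{eq.far}.
\end{proof}

\subsection{The profile of $F$ at a window}
\begin{lemma}\label{lem.profile}
At a window, put $m_n=\int_{1-n}^1f$. Then:
\begin{enumerate}
\item[(i)] $u\le4/3$ on $F$, and $1/2\le\eta\le2+4\kappa$;
\item[(ii)] $m_2\ge\frac89-\frac85\kappa$ and $m_{4/3}\ge\frac23-\frac85\kappa$;
\item[(iii)] $f(1/3)\ge1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $\kappa>0$, then $\kappa/f(1)\le1/6$. The cap contains a triangle over $I$ of the same height, so this height is at most $2\kappa/f(1)\le1/3$. Lemma \ref{lem.moment} gives
\begin{equation}\label{eq.capmoment}
 \int_1^\infty(x-1)f\le\kappa/9 .
\end{equation}
Applied to the part $u\le1$, it gives $(1+\eta)(1-\kappa)\le3(1+\kappa/9)$, so $\eta\le2+4\kappa$. The bound $\eta\ge1/2$ follows from $F\subseteq2L$.

(ii) If $1+\eta\le n$, then $m_n=1-\kappa$. Otherwise put $w=\min(1+\eta,3n/2)$ and $v=n/w\in[2/3,1)$, and let
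\[
 p(t)=v(4-3v)-6v(1-v)\,t/w .
\]
This function decreases, and $p(w)=v(3v-2)\ge0$, with equality if $w<1+\eta$. On $[0,w]$ the function $\mathbf 1_{[0,n]}-p$ is orthogonal to $1$ and $t$ and has sign pattern $-,+,-$. Its integral against a concave function is therefore nonnegative, as one sees by subtracting the secant through the two sign changes. With \eqref{eq.capmoment} we get
\[
 m_n\ge\int_0^{1+\eta}p(t)f(1-t)\,dt\ge p(1)-\kappa\,p(-\tfrac19)\ge p(1)-\tfrac85\kappa .
\]
For $n=2$ we have $p(1)=4v-6v^2+3v^3$, and for $n=4/3$ we have $p(1)=4v-\frac{15}2v^2+\frac92v^3$. Both increase on $[2/3,1]$. Their values at $2/3$ are $8/9$ and $2/3$.

(iii) Suppose $f(1/3)<1/2$. Then for some real $q$, on the support of $f$,
\[
 f(x)<\Lambda(x):=\tfrac12-(\tfrac12-q)(x-\tfrac13).
\]
If $\kappa=0$, this gives $m_{4/3}<2/3$, contrary to (ii). So write $\kappa=1/(36(1+2y))$ with $y>0$. For $x\le1$ we have
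\[
 f(x)\le\Lambda_1(x):=\tfrac16+(\tfrac12+y)(1-x).
\]
Otherwise concavity and $f(1)<1/6$ would give $f<\Lambda_1$ on the cap, whereas the positive part of $\Lambda_1$ has integral $\kappa$ over $x\ge1$.

If $q>0$, the graphs of $\Lambda,\Lambda_1$ and the line $x=1$ bound a triangle in $1/3\le x\le 1$. It lies above the graph of $f$, its centroid has $x\ge7/9$, and its area is
\[
 \Delta=\frac{2q^2}{9(y+q)}.
\]
If $q\le0$, put $\Delta=0$.

For $q\ge8/25$ we have $5q^2(1+2y)\ge y+q$, that is, $\Delta\ge\frac85\kappa$. Then $m_{4/3}<\frac23-\Delta$ contradicts (ii).

For $q<8/25$ the function $\Lambda$ is positive on $[-2/3,1]$. Using \eqref{eq.capmoment} for the cap,
\[
 1=\int(1+\tfrac32x)f<\tfrac{25}{27}+\tfrac{25}{108}q-\tfrac{13}{6}\Delta+\tfrac83\kappa .
\]
The right side is at most $1$ if $q\le0$. If $q>0$, write $y=rq$. The right side minus $1$ is then
\[
 \frac q{27}\Bigl(\frac{25}4-\frac{4r}{1+2rq}-\frac{13}{1+r}\Bigr)
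 \le\frac q{27}\Bigl(\frac{25/4}{1+16r/25}-\frac{13}{1+r}\Bigr)<0 .
\]
This is a contradiction.
\end{proof}

By (iii), $L$ contains a segment of length $1/2$ in the line $u=-1/3$. I denote it by $S$. Also put $W_n=L\cap\{-1\le u\le n-1\}$.

\begin{lemma}\label{lem.slab}
Consider a window with $\omega<1/8$. Let $C$ be a convex body of $u$-width $d$ and area at least $A$, where $d^2\ge4A$. Then
\[
 2V(C,W_2)\ge(\tfrac49-\tfrac23\omega^2)d+\frac{2A}{d},\qquad
 2V(C,W_{4/3})\ge(\tfrac12-\omega^2)d+\frac{4A}{3d}.
\]
If $\eta\le1$, the constant $\frac49$ may be replaced by $\frac12$.
\end{lemma}
\begin{proof}
If $W_n$ has $u$-width $n$, combine \eqref{eq.frob}, \eqref{eq.kappa} and Lemma \ref{lem.profile}(ii). If $\eta\le1$, then $W_2$ has $u$-width $w=1+\eta\in[3/2,2]$ and area at least $1-\kappa$. Apply \eqref{eq.frob} and note that $d/w+wA/d$ decreases in $w$ for $w\le2$.
\end{proof}

\section{Proofs of Theorems \ref{thm.main} and \ref{thm.planar}}
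I prove the two parts of the planar theorem first.

\begin{proof}[Proof of Theorem \ref{thm.planar}\textup{(a)}]
Assume $Z_s\neq\emptyset$ and put
\[
 \Sigma_0=\sum_{e\text{ free}}h_L(u_e)-\sum_{e\text{ not free}}h_G(u_e),
\]
where $e$ runs over the edges of $G$. By the definition of $Z_s$ and Minkowski's inequality, $|Z_s|^{1/2}\le2V(G,Z_s)\le\frac12-s\Sigma_0$. It suffices to show $\Sigma_0\ge1/2$. If there is no window, then $\Sigma_0=2V(G,L)\ge1$.

Otherwise take a window maximizing $\Omega=\omega+2\rho$, which is twice the area of $G$ in the cone over it. The second sum in $\Sigma_0$ is at most $2\Omega$. Expand $2V(G\cap\{u\le1\},S)=D/2$ as a sum over edges. The window contributes $-\omega/3$. The non-free edges belonging to the other window contribute at most $2\Omega$, since $S\subseteq2F$. Hence
\[
 \Sigma_0\ge\tfrac12D+\tfrac13\omega-4\Omega=\tfrac12D-\tfrac{11}3\omega-8\rho .
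\]
By \eqref{eq.omega}, $D\ge3/2$ and
\[
 2D^2(\Sigma_0-\tfrac12)\ge D^3-D^2-\tfrac{22}3D+11+\rho(\tfrac{88}3D-16D^2).
\]
Put $y=D-2\ge-1/2$. At $\rho=0$ and $\rho=1/36$ the right side is, respectively,
\[
 y^3+5y^2+\tfrac23y+\tfrac13\qquad\text{and}\qquad y^3+\tfrac{41}9y^2-\tfrac8{27}y+\tfrac5{27}.
\]
Both are positive, because $y^3\ge-y^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.planar}\textup{(b)}]
Suppose that $Z=Z_{1/4}$ has area greater than $1/16$. There is a window, since otherwise $Z+\frac14L\subseteq G$ violates the Brunn--Minkowski inequality.

Let $G'$ be the intersection of $G$ with the half-planes $u_j\le1$ of the windows $I_j$. Its edges are the windows and some of the free edges of $G$. Let $H'\supseteq H$ be the intersection of the half-planes of these free edges. Two windows are never adjacent, so
\begin{equation}\label{eq.window}
 H'\cap\{u_j=1\}=I_j .
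\end{equation}
Put $Z'=\{z:z+\frac14L\subseteq H'\}\supseteq Z$.

\medskip
\noindent\emph{Step 1. Every window has $\omega<1/8$, and $u<13/12$ on $Z'$.}

Let $\gamma(t)$ be the profile of $H$ at depth $t$, so $\gamma(0)=\omega$. Since $Z+\frac14S\subseteq H$, the chord of $Z$ on the line $u=\frac{13}{12}-t$ has length at most $(\gamma(t)-\frac18)_+$. By Lemma \ref{lem.profile}(i) and $Z\subseteq\frac54F$, only $-\frac7{12}\le t\le\frac{15}4$ occurs. From \eqref{eq.omega} we get $\omega/D\le16/243<1/15$. So for $t<0$ concavity gives $\gamma(t)\le\omega(1+|t|/D)\le\frac16+\frac{|t|}{15}$, and
\begin{equation}\label{eq.outside}
 |Z\cap\{u\ge\tfrac{13}{12}\}|\le\tfrac7{288}+\tfrac{49}{4320}<\tfrac1{27}.
\end{equation}

Assume $\omega\ge1/8$. Then $D\ge2$ by \eqref{eq.omega}. For $0<\tau<D$ and $T=\int_\tau^Dg$, Lemma \ref{lem.moment} gives
\begin{equation}\label{eq.tail}
 \int_\tau^D(t-1)g\le(\tau-1)T+\frac{2T^2}{3g(\tau)} .
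\end{equation}
By \eqref{eq.center} and Lemma \ref{lem.moment} on $[0,3/2]$,
\begin{equation}\label{eq.taillow}
 \int_{3/2}^D(t-1)g\ge\int_0^{3/2}(1-t)g\ge\tfrac38\omega\ge\tfrac3{64}.
\end{equation}
If $g(3/2)\ge1/8$, these two inequalities force $\int_{3/2}^Dg>1/18$, and hence
\begin{equation}\label{eq.small}
 \int_0^{3/2}(g-\tfrac18)<\tfrac1{144}.
\end{equation}
By concavity it follows that $g(3/2)<1/7$ in every case.

I claim that no contact point $p$ has depth $d\in(0,3/2]$. Such a point is far from the endpoints of $I$. Draw $I$ horizontally, say with $p$ on the right boundary of $G$, and let $b$ be the right endpoint of $I$. The part of $F$ to the right of the line $bp$ lies between depths $0$ and $d$. By \eqref{eq.far}, a supporting line of $F$ at $p$ meets $u=1$ at distance more than $1/(2d)\ge1/3$ to the right of $b$.

Together with a supporting line on the left of $G$, this gives a supporting line of $g$ at $d$ whose value at $0$ exceeds $\frac18+\frac13$. The same then holds for the right tangent of $g$ at $3/2$. So $g(t)\le\frac17-\frac15(t-\frac32)$ on $[3/2,D]$, and the left side of \eqref{eq.taillow} is at most $\frac5{98}\cdot\frac{31}{42}<\frac3{64}$. This proves the claim. Consequently $\gamma=g$ on $[0,3/2]$.

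Suppose $g(3/2)\ge1/8$. A nonnegative concave function on an interval has at least the fraction $r^2$ of its integral on any subinterval of relative length $r$. Apply this to $\gamma-\frac18$ on the part of $[-\frac7{12},\frac{15}4]$ where it is nonnegative. By \eqref{eq.small}, $|Z|\le(26/9)^2/144<1/16$, a contradiction.

Suppose $g(3/2)<1/8$. Let $\tau<3/2$ be maximal with $g(\tau)=1/8$, and put $Y=\int_0^\tau(g-\frac18)$. By \eqref{eq.outside}, $Y>\frac1{16}-\frac1{27}>\frac1{40}$. Concavity and $D\ge2$ give $Y\le\tau^2/(16(2-\tau))$, so $\tau>2/5$. Moreover $0\le T\le\frac9{40}-\frac\tau8$. By \eqref{eq.center}, \eqref{eq.tail} and Lemma \ref{lem.moment} for $g-\frac18$,
\[
 0\le\int_0^D(t-1)g\le\frac{\tau^2}{16}-\frac\tau8+\frac1{40}\Bigl(\frac{2\tau}3-1\Bigr)+(\tau-1)T+\frac{16}3T^2 .
\]
The right side is convex in $T$ and negative at $T=0$. At $T=\frac9{40}-\frac\tau8$ it equals $\frac1{48}(\tau-\frac25)(\tau-\frac{12}5)<0$. This is again a contradiction.

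Thus $\omega<1/8$. By \eqref{eq.window} the convex set $Z'+\frac14S$ misses the line $u=1$. By \eqref{eq.outside} it must lie in $u<1$. This completes Step 1.

\medskip
\noindent\emph{Step 2. Mixed area estimates.}

By Step 1, $Z'\subseteq\frac{13}{12}G'$ is a polygon. Write
\[
 h_{Z'}(u_j)=\tfrac12+\tfrac14x_j,\quad\text{so that}\quad x_j<\tfrac73,
\]
and put
\[
 \eps=\tfrac14-|G'|,\qquad \Sigma=\sum_{e}h_L(u_e)+\sum_j(2-x_j)\omega_j ,
\]
where $e$ runs over the edges of $G'$ other than the windows. Summing over all edges of $G'$ gives $|G'|\ge V(G',Z')+\Sigma/8$. At every edge normal of $Z'$ we have $h_{G'}=h_{Z'}+\frac14h_L$, so $V(G',Z')=|Z'|+\frac14V(Z',L)$. Since $|Z'|>1/16$,
\begin{equation}\label{eq.key}
 \alpha+\beta<0,\qquad\text{where}\quad \alpha=\Sigma+8\eps-1,\quad \beta=2V(Z',L)-\tfrac12 .
\end{equation}
Minkowski's inequality gives $\beta\ge0$. The rest of the proof contradicts \eqref{eq.key}.

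Fix a window $I_j$ and drop its index. Let $d>1$ be the $u$-width of $G'$. By Lemma \ref{lem.profile}(i), $G\subseteq\frac43G'$. As $G$ has centroid $0$,
\[
 \int_{G'}(1-u)=|G'|+\int_{G\setminus G'}u\ge|G'|-\tfrac43(d-1)\eps .
\]
Lemma \ref{lem.moment} yields $\omega d^2\le d-\frac32+(4d-2)\eps$. Using $d^2\ge3d-\frac94$, we get
\[
 (1-3\omega)(d-\tfrac32)\ge\tfrac94\omega-(4d-2)\eps .
\]
Put $\delta=\frac94\omega(1+3\omega)$ and $d_0=\frac32+\delta<\frac{19}{10}$. Then $d\ge d_0-9\eps$. Hence for $\frac25\le c\le\frac12$ and $0<n\le2$,
\[
 cd+\frac{n|G'|}{d}+8\eps\ge cd_0+\frac n{4d_0}.
\]
Also
\[
 \frac1{d_0}=\frac23-\frac49\delta+\frac{4\delta^2}{9d_0}\ge\frac23-\frac49\delta+\frac32\omega^2 .
\]
Lemma \ref{lem.slab} now gives
\begin{align*}
 2V(G',W_2)+8\eps&\ge1+\tfrac12\omega+\tfrac9{10}\omega^2,\\
 2V(G',W_{4/3})+8\eps&\ge\tfrac{35}{36}+\tfrac{19}{24}\omega+\tfrac9{10}\omega^2 .
\end{align*}

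Let $L_j=L\cap\{u_j\ge-1\}$, which contains both $W_n$. If there is a second window $I_i$, put
\[
 R_j=\bigl(h_{L_j}(u_i)-2+x_i\bigr)\omega_i ,
\]
and otherwise put $R_j=0$. Comparing terms edge by edge, we find $\Sigma+R_j\ge2V(G',W_n)+(3-n-x)\omega$. Therefore
\begin{align}
 \alpha+R_j&\ge(\tfrac32-x)\omega+\tfrac9{10}\omega^2,\label{eq.A}\\
 \alpha+R_j&\ge-\tfrac1{36}+(\tfrac{59}{24}-x)\omega+\tfrac9{10}\omega^2 .\label{eq.B}
\end{align}
If $\eta\le1$, we may add $d_0/18\ge1/12$ to the right side of \eqref{eq.A}.

\medskip
\noindent\emph{Step 3. The case that $R_j\le0$ for some $j$.}

I show that $\alpha\ge0$. For $x\le3/2$ this follows from \eqref{eq.A}. So let $3/2<x<7/3$, and take $z\in Z'$ maximizing $u$. The chord of $z+\frac14L$ on $u=1$ lies in $I$, by \eqref{eq.window}. Concavity and Lemma \ref{lem.profile} give
\[
 \omega\ge\frac{f(x-2)}4\ge\frac18\cdot\frac{x-2+\eta}{1/3+\eta}\ge\frac3{20}\Bigl(x-\frac32\Bigr).
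\]
If $\eta>1$, this shows $\omega\ge3/64$. So for $\omega<1/25$ we have $\eta\le1$, and the improved form of \eqref{eq.A} gives $\alpha\ge\frac1{12}-\frac56\omega>0$. For $1/25\le\omega<1/8$, inequality \eqref{eq.B} gives
\[
 \alpha\ge-\tfrac1{36}+\tfrac{23}{24}\omega-\tfrac{173}{30}\omega^2 .
\]
The right side is concave and is positive at $1/25$ and at $1/8$.

\medskip
\noindent\emph{Step 4. The case of two windows with $R_1,R_2>0$.}

Let $\omega=\omega_1\ge\omega_2$ and $X=x_1+x_2$. By Lemma \ref{lem.profile}(i) and \eqref{eq.kappa}, $R_1\le x_2\omega+\frac{10}3\omega^3$. So \eqref{eq.A} and \eqref{eq.B} give
\begin{align}
 \alpha&\ge(\tfrac32-X)\omega+\tfrac9{10}\omega^2-\tfrac{10}3\omega^3,\label{eq.A2}\\
 \alpha&\ge-\tfrac1{36}+(\tfrac{59}{24}-X)\omega .\label{eq.B2}
\end{align}
If $X\le3/2$, then $\alpha\ge0$. We may thus assume that $E_0:=\frac38+\frac X4$ exceeds $\frac34$. The loss in $\alpha$ will be recovered from $\beta$, because $Z'$ is long.

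By Lemma \ref{lem.two}, choose $\{i,j\}=\{1,2\}$ with $u_j\le-1/2$ on $I_i$. Since $R_j>0$, the convex set $Z'+\frac14L_j$ has a point with $u_i>1$. It also has a point with $u_i<1$, because $-I_i\subseteq L_j$. By \eqref{eq.window} it meets $I_i$. So $Z'$ has a point with $u_j\le-1/4$, and its $u_j$-width is at least $\frac34+\frac14x_j$. This is at least $E_0$ if $x_i\le3/2$.

Suppose $x_i>3/2$. Take $z\in Z'$ with $u_i(z)=\zeta:=\frac12+\frac14x_i$. For $p\in I_i$ we have $(2-x_i)p\in L$, since $-1\le2-x_i\le\frac12$. By \eqref{eq.window}, the contraction $p\mapsto z+(1-\zeta)p$ maps $I_i$ into itself. Its fixed point $z/\zeta$ therefore lies in $I_i$, and $u_j(z)\le-\zeta/2$. So the $u_j$-width of $Z'$ is at least $\frac34+\frac14x_j+\frac18x_i\ge E_0+\frac1{12}$.

If $E_0>4/3$, then $X>23/6$ and so $x_i>3/2$. Hence the $u_j$-width of $Z'$ is at least
\[
 E=\begin{cases}E_0&\text{if }E_0\le4/3,\\ E_0+\frac1{12}&\text{if }E_0>4/3,\end{cases}
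\]
and $E<13/8$. Apply Lemma \ref{lem.slab} to $Z'$ with $A=1/16$, using $\omega_j\le\omega$. Both of its bounds increase in $d$ for $d\ge3/4$.

For $\omega\le1/20$, the first bound and \eqref{eq.A2} give
\[
 \beta\ge(\tfrac29-\tfrac23\omega^2)(E_0-\tfrac34)-\tfrac12\omega^2,\qquad
 \alpha\ge-4\omega(E_0-\tfrac34)+\tfrac12\omega^2 .
\]
Thus $\alpha+\beta\ge0$. For $1/20\le\omega<1/8$, the second bound and \eqref{eq.B2} give
\[
 \alpha+\beta\ge(\tfrac12-\omega^2)E+\frac1{12E}-\tfrac{19}{36}+(\tfrac{95}{24}-4E_0)\omega .
\]
The right side is concave in $\omega$. At $\omega=1/20$ it is at least
\[
 \frac{119}{400}E_0+\frac1{12E_0}-\frac{95}{288},
\]
which is positive at $E_0=3/4$ and increases from there. At $\omega=1/8$ it equals
\[
 \frac{E-E_0}2-\frac E{64}+\frac1{12E}-\frac{19}{576}.
\]
This is at least $5/576$ if $E_0\le4/3$, and at least $\frac1{24}-\frac{13}{512}+\frac2{39}-\frac{19}{576}>0$ otherwise. So \eqref{eq.key} fails in every case.
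\end{proof}

For Theorem \ref{thm.main} we need the first variation of $\sigma$. The statement about areas in the next lemma is closely related to Saroglou's comparison of the two extremal problems \cite{Sa}. The statement about centroids comes from tilting the facets.

\begin{lemma}\label{lem.variation}
Let $K\subset\RR^3$ minimize $\sigma$ among polytopes with at most $N$ facets. Translate $K$ so that $B=K\cap(-K)$ has volume $\sigma(K)|K|$. Let $F$ be a facet of $K$ and $G=F\cap(-K)$. Then $G$ is a facet of $B$ with the same centroid as $F$. If $G\not\subseteq\partial(-K)$, then $|G|=\frac12\sigma(K)|F|$.
\end{lemma}
\begin{proof}
Let $Q$ run over the facets of $B$, with outer unit normals $n_Q$. Consider weights $\theta_Q\in[0,1]$ with $\theta_Q=1$ if $Q\not\subseteq\partial(-K)$ and $\theta_Q=0$ if $Q\not\subseteq\partial K$. The one-sided derivative of $|K\cap(z-K)|$ at $z=0$ in a direction $v$ is
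\[
 \min_\theta\sum_Q(1-\theta_Q)|Q|\langle n_Q,v\rangle ,
\]
and it is nonpositive for all $v$. By separation, some choice of weights has $\sum(1-\theta_Q)|Q|n_Q=0$. Then also $\sum\theta_Q|Q|n_Q=0$. Replacing $\theta_Q$ by $(\theta_Q+1-\theta_{-Q})/2$, we may assume $\theta_Q+\theta_{-Q}=1$.

Let $B_z$ be defined by the inequalities
\begin{equation}\label{eq.Bz}
 \langle n_Q,x\rangle\le h_B(n_Q)+(1-\theta_Q)\langle n_Q,z\rangle .
\end{equation}
It contains $K\cap(z-K)$, and the mixed volume $V(B,B,B_z)$ is at most $|B|$. Recall Minkowski's inequality $V(B,B,C)^3\ge|B|^2|C|$, in which equality holds only for homothetic bodies \cite{Sch}. It gives $|B_z|\le|B|$.

This also recovers the uniqueness of the optimal center \cite{FR}. If $|K\cap(z-K)|=|B|$, the equality case gives $K\cap(z-K)=B+z/2$. Then $\langle n_Q,z\rangle\le0$ whenever $\theta_Q>0$, and $\sum\theta_Q|Q|n_Q=0$ forces equality for these $Q$. Their normals span $\RR^3$, so $z=0$.

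Let $\langle n,x\rangle\le h$, with $n$ a unit vector, be the inequality of $F$. For an affine function $\psi$, replace it by $\langle n,x\rangle\le h+t\psi(x)$. For small $|t|$ this defines a polytope $K_t$ with at most $N$ facets, and
\[
 |K_t|=|K|+t\int_F\psi+o(t).
\]
Put $\theta=\theta_G$ if $G$ is a facet of $B$, and $\theta=0$ otherwise. Define $B_{t,z}$ by adding $\theta t\psi(x)$ to the right side of \eqref{eq.Bz} for $Q=G$, and $\theta t\psi(z-x)$ for $Q=-G$. Then $K_t\cap(z-K_t)\subseteq B_{t,z}$.

At $(t,z)=(0,0)$ these inequalities define distinct facets. So $|B_{t,z}|$ is continuously differentiable nearby, and its $t$-derivative at $(0,0)$ is $2\theta\int_G\psi$. By uniqueness, the optimal $z$ for $K_t$ tends to $0$ with $t$. Hence
\[
 \sigma(K_t)|K_t|\le|B|+2t\theta\int_G\psi+o(t).
\]
Since $\sigma(K_t)\ge\sigma(K)$ for both signs of $t$, we obtain $2\theta\int_G\psi=\sigma(K)\int_F\psi$ for every affine $\psi$. All assertions follow.
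\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The function $\sigma$ is continuous and affine invariant. If the theorem fails, it fails for a polytope, say with $N$ facets. By John's theorem and compactness, $\sigma$ attains a minimum among polytopes with at most $N$ facets. Take a minimizer $K$, so $\sigma(K)<1/2$, and take $B$ as in Lemma \ref{lem.variation}. If $d_F$ is the distance from $0$ to the plane of a facet $F$ of $K$, then
\begin{equation}\label{eq.sum}
 |K|-|B|=|(-K)\setminus K|=\sum_Fd_F\int_1^\infty|\lambda F\cap(-K)|\,d\lambda .
\end{equation}
Facets whose plane supports $-K$ contribute nothing.

Fix any other facet $F$. Let $H$ be the section of $-K$ by its plane, and let $G=F\cap H$. By Lemma \ref{lem.variation}, $|G|<|F|/4$, and $F$ and $G$ have a common centroid $c$. So Theorem \ref{thm.planar} applies to $F-c$ and $H-c$.

Put $T_\lambda=\lambda F\cap(-K)$ and $s=(\lambda-1)/(\lambda+1)$. Since $-F\subseteq-K$ and $(1-s)\lambda-s=1$, convexity gives
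\[
 (1-s)T_\lambda-sF\subseteq H .
\]
Therefore $(1-s)(T_\lambda-\lambda c)\subseteq Z_s$. The function $\varphi(\tau)=(|T_{1+\tau}|/|G|)^{1/2}$, $\tau\ge0$, is concave on its support by the Brunn--Minkowski inequality. Theorem \ref{thm.planar} gives
\[
 \varphi\le\varphi(0)=1,\qquad \varphi(2/3)\le2/3 .
\]
If $\varphi$ vanishes beyond $2/3$, then $\int\varphi^2\le2/3$. Otherwise $\varphi$ has a supporting line at $2/3$ of slope $-m\le-1/2$, and
\[
 \int_0^\infty\varphi^2\le\int_0^\infty\min\bigl\{1,\bigl(\tfrac23-m(\tau-\tfrac23)\bigr)_+\bigr\}^2\,d\tau
 =\Bigl(\frac23-\frac1{3m}\Bigr)+\frac1{3m}=\frac23 .
\]
So the term of $F$ in \eqref{eq.sum} is at most $\frac23d_F|G|$. This is the total volume of the two cones from $0$ over the facets $G$ and $-G$ of $B$. These facets are all distinct as $F$ varies, because $G\not\subseteq\partial(-K)$ while $-G\subseteq\partial(-K)$. Hence $|K|-|B|\le|B|$, which contradicts $\sigma(K)<1/2$.
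\end{proof}

\section{The Blaschke body and further questions}
The \emph{Blaschke body} $\nabla K$ is the origin-symmetric body whose surface area measure is the average of those of $K$ and $-K$. One has $|K|\le|\nabla K|$ by the Kneser--S\"uss inequality. Two bodies whose orthogonal projections have equal areas in every direction have the same Blaschke body. See \cite{Sch} for both facts. The passage from Theorem \ref{thm.main} to the following bound is due to \cite{BBMP}; I include the short argument.

\begin{corollary}
Every convex body $K\subset\RR^3$ satisfies $|\nabla K|\le\sqrt2\,|K|$. If two convex bodies in $\RR^3$ have projections of equal area in every direction, then their volumes differ by a factor of at most $\sqrt2$. Both bounds are sharp.
\end{corollary}
\begin{proof}
By Theorem \ref{thm.main} we may translate $K$ so that it contains a body $B=-B$ with $|B|\ge|K|/2$. Since $h_B$ is even, Minkowski's inequality gives
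\[
 |\nabla K|^{2/3}|B|^{1/3}\le V(\nabla K,\nabla K,B)=V(K,K,B)\le|K| .
\]
This proves the first bound, and the second follows. A tetrahedron $T$ with centroid $0$ has $\nabla T=\sqrt2\,(T\cap(-T))$, of volume $\sqrt2\,|T|$.
\end{proof}

The proof of Theorem \ref{thm.main} passes through polytopes and does not identify the equality cases. I expect that tetrahedra are the only ones. It also does not show that the center of symmetry can be taken at the centroid.

The proof of Lemma \ref{lem.variation} works in every dimension. For a simplex in $\RR^n$ the section $H$ is $-\frac{n-1}{n+1}F$, and this lies inside $F$ only when $n\le3$. For $n\ge4$ an analogue of Theorem \ref{thm.planar} would thus have to be sharp for a configuration in which $H$ crosses every facet of $F$. The conjecture remains open in those dimensions.

\end{document}
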